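\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\newcommand{\IZ}{\mathbb Z}
\newcommand{\IS}{\mathbb S}
\newcommand{\IC}{\mathbb C}
\newcommand{\IH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PSL}{PSL}

\title{The $(p,q)$-hyperbolic lattices; $p,q\geq 7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a lattice of hyperbolic $3$-space is generated by two elements of finite orders at least $7$ if and only if it arises by $(p,0)$-$(q,0)$ Dehn surgery, $p,q\geq 7$, on a hyperbolic two-bridge knot or link. We assume nothing about arithmeticity or the parity of the orders, and $7$ cannot be replaced by $6$. Except for two knots, we also locate the axes of the generators.
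\end{abstract}

\section{Introduction}

Two-bridge links supply infinitely many lattices in $\PSL(2,\IC)$ with two generators of finite order. For a two-bridge knot or link $K$, let $\cO(K;p,q)$ be the orbifold given by $(p,0)$-$(q,0)$ Dehn surgery on $K$. Its underlying space is $\IS^3$ and its singular set is $K$, with orders $p$ and $q$ on the components ($p=q$ for a knot). Two meridians generate its fundamental group. The basic question about lattices with two elliptic generators is how far this construction accounts for them.

Maclachlan and Martin showed that only finitely many such lattices are arithmetic \cite{MM1}. In \cite{MM} they listed the arithmetic ones with $p,q\geq 6$, using discriminant bounds and a computer search. There are sixteen. Two, called $\G_{20}$ and $\G_{21}$, are non-uniform and have $p=q=6$. Each of the other fourteen was recognised, once found, as a two-bridge surgery from the list of Hilden, Lozano and Montesinos \cite{HLM}. In this paper we show that from order $7$ onwards this pattern holds for all lattices, arithmetic or not.

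Several other cases have been classified. These include the arithmetic lattices with a generator of order $4$ \cite{MSY}, the groups whose commutator is elliptic \cite{MM3}, and groups with real parameters \cite{KK}. Building on work of Boileau and Zimmermann \cite{BZ} and Adams \cite{Ad1}, Agol announced a classification of the non-free Kleinian groups with two parabolic generators. A full proof is due to Akiyoshi, Ohshika, Parker, Sakuma and Yoshida \cite{AOPSY}. The result closest to ours is the recent theorem of Martin and Schillewaert \cite{MS}, which extends this classification to two elliptic generators of \emph{even} order. These topological results all reduce the orders of both generators to $2$ and apply the orbifold theorem to the resulting dihedral group. If an order is odd there is no such quotient. Indeed \cite{MS} gives compact examples, with orders $(3,4)$ and $(3,5)$, for which the conclusion fails.

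\medskip

We outline the proof and the source of the number $7$. Drilling out the axes of the generators gives a cusped lattice, in which the generators lift to two parabolic elements. If these generate a lattice, the parabolic classification finishes the argument. The difficulty is that they might generate a group $H$ of infinite co-volume which becomes a lattice only when the axes are filled back in. For a fixed $H$ and sufficiently long fillings such behaviour is controlled by general theory, as in \cite{AGM}. We need a bound which is independent of $H$ and is sharp.

We compare two area estimates. A new relation created by the filling gives a pleated planar surface, as in the work of Agol \cite{Ag1} and Lackenby \cite{La}. Its area forces the convex hull of the limit set of $H$ deep into some horoball. But the boundary of that hull has little area to spare, since after adding the involution which inverts both generators its quotient has area $2\pi$. The comparison succeeds because meridians may be assumed to have length at least $\mu=2^{1/4}$, and
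\[ 7\mu-2\pi=2.041\ldots\;>\;\pi-\mu=1.952\ldots. \]
Horoballs preserved by an involution escape this estimate. We treat them by enlarging the group with the Klein--Maskit combination theorem, in the spirit of the windmills of \cite{DGO}. No computer search is used.

\medskip

Our main result is the following.

\begin{theorem}\label{main}
Let $\G=\langle f,g\rangle$ be a lattice in $\PSL(2,\IC)$, where $f$ and $g$ have finite orders at least $7$. Let $p$ and $q$ be the orders of the pointwise stabilisers in $\G$ of their axes. Then $\IH^3/\G$ is the orbifold $\cO(K;p,q)$ for some hyperbolic two-bridge knot or link $K$. Conversely, every such orbifold with $p,q\geq 7$ arises in this way.
\end{theorem}

The groups $\G_{20}$ and $\G_{21}$ show that the theorem is false with $6$ in place of $7$. When $p$ and $q$ are both even it follows from \cite{MS}, which we do not use. The proof also identifies the generators. A rotation is \emph{primitive} if its angle is $\pm2\pi/n$, where $n$ is the order of the pointwise stabiliser of its axis.

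\begin{theorem}\label{pairs}
In Theorem \ref{main}, suppose that $K$ is neither the figure eight knot nor the knot $5_2$. Then the primitive rotations about the axes of $f$ and $g$ are, up to inversion and simultaneous conjugation, the upper or the lower meridian pair of $K$.
\end{theorem}

\begin{corollary}\label{thin}
A Kleinian group generated by two elements of finite orders at least $7$ has infinite co-volume if it contains a parabolic element or a non-cyclic finite subgroup.
\end{corollary}

\begin{corollary}\label{two}
A lattice generated by an involution and an element of finite order at least $7$ contains the group of some $\cO(K;p,p)$ with index at most two.
\end{corollary}

\noindent{\bf Notes.} The generalised triangle groups $\langle f,g: f^p=g^q=w^2=1\rangle$ mentioned in \cite[\S 1]{MM} are not exceptions to Theorem \ref{main}. When $1/p+1/q<1/2$ they have finite index subgroups of deficiency greater than one \cite{BMS}, and so are not lattices. We do not classify the groups of infinite co-volume, nor the lattices with a generator of order $3,4,5$ or $6$.

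\section{Two-generator Lattices}

We write $\Lambda(G)$ and $\Omega(G)$ for the limit set and the ordinary set of a Kleinian group $G$. A \emph{turnover} is a hyperbolic sphere with three cone points or punctures.

Let $\G=\langle f,g\rangle$ be as in Theorem \ref{main}. In a lattice, distinct axes of order at least $7$ do not meet, even at infinity. Such an axis cannot end at a cusp, so its stabiliser acts on it co-compactly. Let $\tau$ be the common perpendicular segment of the axes of $f$ and $g$, and let $h$ be the half-turn about $\tau$. Then $h$ inverts $f$ and $g$, so $\G^*=\langle f,g,h\rangle$ contains $\G$ with index at most two.

The rotations about these two axes which are primitive in $\G^*$ generate a group between $\G$ and $\G^*$. If Theorem \ref{main} holds for this group, then its finite subgroups are cyclic, so it omits $h$ and equals $\G$. \emph{We therefore assume that $f$ and $g$ are primitive in $\G^*$, of orders $p$ and $q$.} Let $\Sigma$ be the union of the $\G^*$-translates of their axes.

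\subsection{Parameters}

Put $\beta(e)=\tr^2e-4$ and $\gamma(e,\phi)=\tr[e,\phi]-2$. With $\beta=\beta(e)$ and $\gamma=\gamma(e,\phi)$, we have the identities of Gehring and Martin \cite{GM}
\begin{equation}\label{GMid}
\gamma(e,\phi e\phi^{-1})=\gamma(\gamma-\beta),\qquad
\gamma(e,\phi e\phi^{-1}e\phi)=\gamma(1+\beta-\gamma)^2 .
\end{equation}
They are easily checked by taking $e$ diagonal. If $e$ and $\phi$ are elliptic with axes at complex distance $\delta+i\theta$, then
\begin{equation}\label{dist}
4\gamma(e,\phi)=\beta(e)\beta(\phi)\sinh^2(\delta+i\theta).
\end{equation}

Suppose that a plane bounds open half-spaces $U$ and $U'$, that the $p$ images of $U$ under $\langle f\rangle$ are disjoint, and that the $q$ images of $U'$ under $\langle g\rangle$ are disjoint. Then $\G=\langle f\rangle*\langle g\rangle$ by Klein's combination theorem. A lattice is not virtually free, so there is no such plane. We call this the \emph{Klein criterion}.

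\subsection{Triangle subgroups}

\begin{lemma}\label{notri}
There are no $x,y\in\G^*$ with $x^2=y^3=1$ such that $y^{-1}x$ is a rotation through $2\pi/n$, $n\geq 7$.
\end{lemma}
\begin{proof}
Such elements have the traces of the standard generators of the $(2,3,n)$-triangle group, and so generate that group. Martin \cite{Mar} proved that in any Kleinian group the distinct translates of the invariant plane of such a subgroup are disjoint. These planes are locally finite, so they are dual to a tree.

Suppose that one of the planes is disjoint from the axes of $f$ and $g$ and separates them. Let $U$ be the side containing the axis of $g$. No non-trivial power of $f$ preserves the plane. The images of $U$ under $\langle f\rangle$ therefore have disjoint boundaries. They all miss the axis of $f$, and none contains another because $f$ has finite order. Hence they are disjoint. The same holds for $g$ and the other side, contrary to the Klein criterion.

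A plane of the family which meets the axis of $f$ is $f$-invariant, and so is perpendicular to that axis. Thus $f$ preserves each complementary region which its axis meets, and these regions form a subtree. The same is true of $g$. By the last paragraph the two subtrees meet. So $\G$ preserves a complementary region, which is impossible for a lattice.
\end{proof}

\begin{lemma}\label{gammabound}
If $e\in\G^*$ is a primitive rotation of order at least $7$, and $\phi\in\G^*$ has $\gamma(e,\phi)\neq0$, then $|\gamma(e,\phi)|\geq|\beta(e)|$.
\end{lemma}
\begin{proof}
Here $-1<\beta<0$. The number $\gamma(e,\phi)$ depends only on the relative position of the oriented axis of $e$ and its image under $\phi$, and a bound on it bounds their distance. So we may choose $\phi$ with $|\gamma|$ non-zero and least, and we may assume $\gamma\neq\beta$.

Put $e'=\phi e\phi^{-1}$. If $\gamma=1+\beta$ then $\tr(ee')=1$ and $\tr(ee'e)=0$, contrary to Lemma \ref{notri}. So minimality and (\ref{GMid}) give $|\gamma-\beta|\geq1$ and $|\gamma-\beta-1|\geq1$. Hence
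\[ |\gamma|^2=(1+\beta)|\gamma-\beta|^2-\beta|\gamma-\beta-1|^2+\beta(1+\beta)\geq1+\beta+\beta^2>\beta^2. \]
\end{proof}

\begin{lemma}\label{clear}
The interior of $\tau$ is disjoint from $\Sigma$.
\end{lemma}
\begin{proof}
Suppose that an axis in $\Sigma$, with primitive rotation $e$, meets $\tau$ at an interior point, at distances $\delta_1,\delta_2$ from the axes of $f,g$. This axis meets its image under $h$. It is therefore $h$-invariant, and so perpendicular to $\tau$. Lemma \ref{gammabound} and (\ref{dist}) give
\[ \cosh\delta_1\,\sin(\pi/p)\geq1,\qquad \cosh\delta_2\,\sin(\pi/q)\geq1 . \]
By the formula for the angle of parallelism, the plane perpendicular to $\tau$ at this point violates the Klein criterion.
\end{proof}

\subsection{Drilling}

The complement of a collection of disjoint simple closed geodesics in a hyperbolic $3$-manifold of finite volume is hyperbolic of finite volume; see \cite{Ag2}. Apply this to a finite manifold cover of $\IH^3/\G^*$ and use the orbifold theorem \cite{BLP}. We find that
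\[ (\IH^3\setminus\Sigma)/\G^*\cong\IH^3/\Pi \]
for a lattice $\Pi$. The kernel $N=\pi_1(\IH^3\setminus\Sigma)$ of $\Pi\to\G^*$ is torsion-free.

Let $\cC\subset\hat\IC$ be the set of parabolic fixed points of $\Pi$ belonging to the new cusps. Each $v\in\cC$ corresponds to an axis in $\Sigma$, of order $p_v\in\{p,q\}$. It has a parabolic \emph{meridian} $u_v$, defined up to inversion, which maps to the primitive rotation about that axis. Put $r_v=u_v^{p_v}$. The elements $r_v$ generate $N$, since $\IH^3$ is simply connected. The stabiliser $\Pi_v$ normalises $\langle u_v\rangle$, every translation in $\Pi_v$ parallel to $u_v$ is a power of $u_v$, and
\begin{equation}\label{periph}
N\cap\Pi_v=\langle r_v\rangle .
\end{equation}

By Lemma \ref{clear} we can lift the interior of $\tau$ to the universal cover of $\IH^3\setminus\Sigma$. Its ends give distinct points $x_a,x_b\in\cC$, with meridians $a,b$ mapping to $f,g$. The lift of $h$ fixing this arc is an involution fixing $x_a$ and $x_b$, and so it inverts $a$ and $b$. We denote it by $h$ again, and put
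\[ H=\langle a,b\rangle,\qquad H^*=\langle a,b,h\rangle . \]

\subsection{Two parabolic generators}

A non-free Kleinian group generated by two non-commuting parabolics is a hyperbolic two-bridge link group or a Heckoid group \cite[Theorem 1.1]{AOPSY}. In the first case the generators are the upper or lower meridian pair, and in the second they are the standard pair, up to inversion and simultaneous conjugation \cite{ALSS}. Heckoid groups have infinite co-volume. We need the following consequence of this and other known results.

\begin{lemma}\label{cases}
If $H$ is not a lattice then it is geometrically finite, and one of the following holds.
\begin{enumerate}
\item[\rm(I)] $H$ is a Heckoid group and $\Omega(H)/H$ is a union of turnovers.
\item[\rm(II)] $H$ is free and $\Omega(H)/H$ is a four-times punctured sphere.
\item[\rm(III)] $H$ is free, with exactly one conjugacy class of maximal parabolic subgroups $\langle c\rangle$ besides those of $\langle a\rangle$ and $\langle b\rangle$. The quotient $\Omega(H)/H$ consists of two thrice-punctured spheres, covered by two $c$-invariant round discs. The stabilisers $F_+,F_-$ of these discs generate $H$. Each sphere has one puncture corresponding to $c$, and two corresponding to conjugates of $a$ or $b$.
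\end{enumerate}
In cases {\rm(I)} and {\rm(II)} every parabolic fixed point of $H$ lies in the orbit of $x_a$ or $x_b$.
\end{lemma}
\begin{proof}
For Heckoid groups see \cite[\S\S1, 3]{AOPSY}. Suppose that $H$ is free. If it were geometrically infinite, then by tameness \cite{Ag3,CG} and the covering theorem \cite{Can} it would be a virtual fibre of $\Pi$. It would then be a surface group generated by two peripheral elements. Such a group is a thrice-punctured sphere group and so is Fuchsian, a contradiction. The geometrically finite free groups on two parabolics are the groups (II) of the Riley slice and the cusp groups (III) on its boundary \cite{MaSw,KS}.
\end{proof}

\section{The possible values of $\rho$}

Two meridians with different fixed points can be normalised as
\[ u=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad u'=\begin{pmatrix}1&0\\-\rho&1\end{pmatrix}. \]
The parameter $\rho=\rho(u,u')$ changes sign when a meridian is inverted, and $|\rho|\geq1$ by the Shimizu--Leutbecher lemma. The next lemma is an orbifold counterpart of a theorem of Adams on waist size \cite{Ad2}.

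\begin{lemma}\label{waist}
Either two meridians generate the group of the figure eight knot or of the knot $5_2$, or else $|\rho|\geq\sqrt2$ for every pair of meridians with different fixed points.
\end{lemma}
\begin{proof}
The value $\rho=\pm1$ does not occur. For if $\rho=1$ then $\tr(uu')=1$ and $\tr(uu'u)=0$, and the images of these elements in $\G^*$ contradict Lemma \ref{notri}.

The values of $|\rho|$ measure distances between horoballs, and so form a discrete set. Choose a pair with $|\rho|$ least and $\Re\rho\geq0$, and suppose $|\rho|<\sqrt2$. If $\phi\in\Pi$ has lower right entry $d$, then $\rho(u,\phi u'\phi^{-1})=\rho d^2$. For the words $u'u$, $[u',u]$ and $[u',u]u'u$ this entry is, up to sign,
\[ Q_1=\rho-1,\qquad Q_2=\rho^2-\rho+1,\qquad Q_3=\rho^3-\rho^2+2\rho-1 . \]
The roots of $Q_2$ give the figure eight knot group, and the non-real roots of $Q_3$ give the group of $5_2$ \cite{Ril1,Ril2}. The real root of $Q_3$ lies in $(0,1)$. So we may suppose that no $Q_j$ vanishes, and then $|Q_j|\geq1$ by minimality.

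Put $\nu=|\rho|^2\in[1,2)$, $s=2\Re\rho$, $\sigma=1-s$ and $\epsilon=2-\nu$. Using $\rho^2=s\rho-\nu$ we obtain
\begin{align*}
|Q_1|^2-1&=\nu-s,\\
|Q_2|^2-1&=\sigma(\nu-s)-\nu\epsilon,\\
|Q_3|^2-1&=\nu\epsilon(\epsilon-\sigma)-s\bigl(\epsilon+\nu\epsilon\sigma+\sigma(\nu^2-s)\bigr).
\end{align*}
The first two lines give $s\leq\nu$ and $0<\epsilon\leq\sigma$. The third then forces $s=0$ and $\epsilon=\sigma=1$, so $\rho=\pm i$. But then $\rho(u,u'uu'^{-1})=\rho^2=-1$, which we have excluded.
\end{proof}

\emph{Until the end of \S\ref{fincov} we assume that $|\rho|\geq\sqrt2$ for all pairs.} Put $\mu=2^{1/4}=1.189207\ldots$.

For $v\in\cC$, by \emph{$v$-coordinates} we mean upper half-space coordinates $(z,t)$ with $v=\infty$ and $u_v(z)=z+\mu$. Then $r_v$ is translation by $P_v=p_v\mu>8.32$, and the elements of $\Pi_v$ have the form $z\mapsto\pm z+\mbox{const}$. Let $B_v$ be the open horoball $\{t>1\}$. In $v$-coordinates $B_{v'}$ has diameter $\mu^2/|\rho(u_v,u_{v'})|\leq1$, so these horoballs are disjoint. If $z,z'$ are coordinates for distinct points $v,v'$, then
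\begin{equation}\label{change}
|z-z(v')|\;|z'-z'(v)|\leq1,
\end{equation}
since the left side is constant and equal to that diameter. Also, an involution of $\Pi$ which does not fix $v$ moves $B_v$ off itself. Its axis therefore misses $B_v$, and its fixed points are at distance at most $2$ in $v$-coordinates.

For $S\subset\hat\IC$ we write $D_v(S)$ for the Euclidean diameter of $S\setminus\{v\}$ in $v$-coordinates.

\section{Relations}

Call a subgroup $G$ of $\Pi$ \emph{saturated} if $r_v\in G$ for every $v\in\cC\cap\Lambda(G)$. In that case let $N_G$ be the normal subgroup of $G$ generated by these $r_v$. If $G$ is geometrically finite, every point of $\cC\cap\Lambda(G)$ is a parabolic fixed point of $G$, since it is not a conical limit point.

Call $v\in\cC\setminus\Lambda(G)$ \emph{wide} for $G$ if $D_v(\Lambda(G))>4.75$. The constant comes from the increasing function
\[ A(R)=2\sqrt{R^2-1}-2\arccos(1/R),\qquad R\geq1 . \]
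This is the area of the part of the upper half-plane above height $1$ and below a geodesic of Euclidean radius $R$. We have
\begin{equation}\label{numA}
2.03<A(2.375)<2.04<7\mu-2\pi .
\end{equation}

\begin{theorem}\label{relations}
If $G$ is saturated and has no wide points, then $G\cap N=N_G$.
\end{theorem}
\begin{proof}
Suppose not, and choose $w=r_{v_1}^{k_1}\cdots r_{v_n}^{k_n}$ in $(G\cap N)\setminus N_G$ with $n$ least. Let $X$ be a disc with $n$ punctures. The factorisation gives a homomorphism $\pi_1X\to N$ taking the boundary loop to $w$. It labels each lift of a puncture to the universal cover $\tilde X$ by a point of $\cC$. Any other standard system of loops about the punctures gives another factorisation of $w$ of length $n$. Minimality has two consequences.

(i) \emph{Lift a simple arc from a puncture to $\partial X$ so that it ends on the boundary line corresponding to $w$. Then the label $v$ at its other end is not in $\Lambda(G)$.} Indeed $w$ has a factorisation of length $n$ beginning with a power of $r_v$. If $v\in\Lambda(G)$ we could cancel this factor and obtain a shorter counterexample.

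(ii) \emph{The ends of a lift of an essential simple arc between punctures have different labels.} Suppose that both labels are $v$. If the punctures are different, their two factors combine into one. If they are the same, the arc encloses at least one other puncture. The loop around the enclosed punctures maps to $N\cap\Pi_v$, so by (\ref{periph}) we can again shorten the factorisation.

By (i), $n\geq2$. As $N$ is torsion-free, $w$ is parabolic or loxodromic. Label its boundary line by a fixed point of $w$, which lies in $\Lambda(G)$, and label the other boundary lines equivariantly. Regard $\partial X$ as one more puncture, and divide $X$ into $2(n-1)$ triangles, each with exactly one vertex there. By (i) and (ii) every lifted triangle has three distinct labels, and so spans an ideal triangle in $\IH^3$.

This is Thurston's construction of a pleated surface \cite{Th}. After completion it gives $X$ a hyperbolic structure of area $2\pi(n-1)$, with cusps at the punctures, and an equivariant $1$-Lipschitz map $\tilde X\to\IH^3$. If $w$ is parabolic then $\partial X$ is another cusp. Otherwise it is a closed geodesic, and the line corresponding to $w$ maps to the axis of $w$.

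Near a cusp labelled $v$, the surface maps to a vertical wall in $v$-coordinates. Normalise the intrinsic height at this cusp to agree with $t$ there, and take the horodisc of intrinsic height greater than $1$. Its intersection with $\tilde X$ maps into $B_v$, and its period is at least $7\mu$.

These horodiscs are disjoint. Otherwise, shrink them all at the same rate until the last overlap becomes a tangency. The geodesic through that tangency projects to an essential simple arc. It has a point in both of the original horodiscs, so its two labels agree, contrary to (ii).

Whenever a boundary line of $\tilde X$ enters one of the horodiscs, draw the perpendicular from the cusp to that line and call its image in $X$ a \emph{contact}. Contacts are disjoint simple arcs. By (i) the label $v$ of a contact is not in $\Lambda(G)$. Since $v$ is not wide, the axis of $w$ rises to height at most $2.375$ in $v$-coordinates. The same bound then holds for the intrinsic height of the boundary line. So a puncture with at most one contact has a cusp neighbourhood in $X$ of area at least $7\mu-A(2.375)>2\pi$.

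As $X$ has area $2\pi(n-1)$, some puncture has at least two contacts. The contacts of such a puncture cut $X$ into pieces, each a triangle with angles $0,\pi/2,\pi/2$, possibly containing other punctures. Among all the pieces arising from all such punctures, choose one which is minimal under inclusion. Each of the $n'$ punctures inside it has at most one contact, and their cusp neighbourhoods lie inside it. Its area is therefore strictly greater than $2\pi n'$, even if $n'=0$. By the Gauss--Bonnet theorem its area equals $2\pi n'$, a contradiction.
\end{proof}

\section{Convex Hulls}

We now bound the size of a limit set by the area of the boundary of its convex hull. The rigid case is immediate.

\begin{lemma}\label{turn}
If $G<\Pi$ and every component of $\Omega(G)$ is a round disc whose quotient is a turnover, then $G$ has no wide points.
\end{lemma}
\begin{proof}
Let $v\in\cC\setminus\Lambda(G)$. Its stabiliser in $G$ has order $d\leq2$. In $v$-coordinates its component of $\Omega(G)$ is the exterior of a circle, of radius $R$ say. If $R>1$, the hemisphere over this circle meets $B_v$ in a disc of area $2\pi(R-1)$. The quotient of this disc by the stabiliser embeds in the turnover, which has area at most $2\pi/d$. Thus $R\leq2$.
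\end{proof}

A subset of $\hat\IC\setminus\{v\}$ is \emph{chained at $v$} if any two of its points are joined by a finite sequence of its points, with steps of length at most $2$ in $v$-coordinates. The geodesics joining consecutive points of such a sequence miss $B_v$.

Let $S\subset\hat\IC$ be closed, with convex hull $Y\subset\IH^3$. If $S$ lies in a circle, we take $\partial Y$ to be the double of $Y$.

\begin{lemma}\label{areas}
Let $v\in\cC$ and use $v$-coordinates.
\begin{enumerate}
\item[\rm(a)] If $v\notin S$, and $S$ is chained at $v$ with diameter $2R\geq2$, then $\partial Y\cap B_v$ has area at least $2A(R)$.
\item[\rm(b)] If $v\in S$, and $S\setminus\{v\}$ is bounded and chained at $v$, then $\partial Y\cap B_v$ has area at least $2D_v(S)$.
\item[\rm(c)] Suppose that $v\in S$, and that $S\setminus\{v\}$ is non-empty, lies in a horizontal strip and is invariant under $z\mapsto z+P$. Let $2C$ be the area of $\partial Y\cap B_v$ per period. If $P\leq2$ then $C\geq P$. If $P\geq8.32$ and $S$ has a subset chained at $v$ of diameter at least $4.75$, then $C>6.36$. If this diameter is at least $6$, then $C>7.25$.
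\end{enumerate}
\end{lemma}
\begin{proof}
Almost every horizontal line in a given direction is transverse to $\partial Y$. Each bounded component of its intersection with $Y$ then accounts for two points of $\partial Y$.

(a) Choose $z_1,z_2\in S$ at distance $2R$. Horizontal orthogonal projection onto the vertical plane through them is $1$-Lipschitz in the hyperbolic metric. The geodesic from $z_1$ to $z_2$, together with the geodesics of a chain between them, bounds a union of ideal triangles in $Y$. The projection of this boundary winds once around each point lying below the first geodesic and above height $1$. So $Y$ projects onto this region, and $\partial Y$ covers almost all of it at least twice.

For (b) and (c), let $\ell(t)$ be the Euclidean length of the section of $\partial Y$ at height $t$, taken per period in (c). The area in question is at least $\int_1^\infty\ell(t)t^{-2}dt$. Since $\infty\in S$, the set $Y$ contains the vertical ray above each of its points. So for $t>1$, the points at height $t$ above a chained subset of $S$ lie in a single component $Q_t$ of the section of $Y$. If $Q_t$ is bounded, then by Crofton's formula it contributes to $\ell(t)$ at least the perimeter of its Euclidean convex hull. This proves (b).

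(c) For $z\in S\setminus\{v\}$, consider the geodesics from $z$ to $z\pm P$. If $P\leq2$ they show that every section with $t>1$ contains a line, and so $\ell(t)\geq2P$. In general they show that the section contains the segment $[z-\xi,z+\xi]$, where $\xi=t^2/P$.

Let the chained set have diameter at least $D$. If $Q_t$ is unbounded then $\ell(t)\geq2P$. Otherwise $Q_t$ is disjoint from its translates, and the segments just found show that its convex hull has perimeter at least $2D+4\xi$. For $D\leq6$ and $P\geq8.32$ it follows that
\[ C\geq\int_1^\infty\min\Bigl\{P,\;D+\frac{2t^2}{P}\Bigr\}\frac{dt}{t^2}
= D+2\sqrt{2-\frac{2D}{P}}-\frac2P . \]
This increases with $P$. At $P=8.32$ it equals $6.362\ldots$ for $D=4.75$, and $7.253\ldots$ for $D=6$.
\end{proof}

\section{Free Products}

We say that $H$ is \emph{flexible} if it is of type (II), or if it is of type (III), the fixed point of $c$ lies in $\cC$, and $c$ is not parallel to the meridian there. In this section and the next we assume that $H$ is flexible. The remaining cases will follow from Lemma \ref{turn}. Since $H$ is free,
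\begin{equation}\label{amalg}
H^*=\langle a,h\rangle*_{\langle h\rangle}\langle h,b\rangle .
\end{equation}

We enlarge $H^*$ by adjoining some of the elements $r_v$. A group $G$ with $H^*\leq G\leq\Pi$ is \emph{admissible of level $k$} if it is geometrically finite and saturated, and the following hold.
\begin{enumerate}
\item[(A1)] There is a retraction $G\to H^*$ taking $N_G$ into the normal closure of $a^p$ and $b^q$.
\item[(A2)] $\Omega(G)/G$ is a sphere with two cone points of order $2$ and $k+2$ punctures. The punctures correspond to inequivalent points $x_a,x_b,y_1,\ldots,y_k$ of $\cC$. Their stabilisers are infinite dihedral, with translation subgroups generated by $a,b,r_{y_1},\ldots,r_{y_k}$.
\item[(A3)] Every involution in $G$ has a fixed point in $\Lambda(G)$.
\item[(A4)] $\Lambda(G)$ is chained at every $v\in\cC\setminus\Lambda(G)$.
\end{enumerate}
We call the points of $\Omega(G)$ above the two cone points \emph{elliptic points}.

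\subsection{The first group}

\begin{lemma}\label{start}
There is an admissible group $G_0$ of level $0$.
\end{lemma}
\begin{proof}
The $H^*$-translates of the axis of $h$ form a connected graph on the orbits of $x_a$ and $x_b$, and these orbits are dense in $\Lambda(H^*)$. Each edge is the axis of an involution, so its ends are at distance at most $2$ as seen from any $v\in\cC\setminus\Lambda(H^*)$. Thus $H^*$ satisfies (A4). It satisfies (A3) by (\ref{amalg}).

In case (II) take $G_0=H^*$. The involution $h$ exchanges the two punctures of $\Omega(H)/H$ at $x_a$, and also the two at $x_b$. This gives (A2), and the other conditions are clear.

In case (III) let $v$ be the fixed point of $c$. Rotate and translate $v$-coordinates so that $c(z)=z+L$ with $L>0$, and $F_\pm$ stabilises the half-plane $\{\pm\Im z>W/2\}$, where $W\geq0$. Each $F_\pm$ is conjugate to the level two congruence subgroup of the modular group, so its isometric circles have radius at most $L/4$. If $W>L/2$, the first combination theorem \cite[VII.C.2]{Mas}, applied along the real axis, gives $H=F_+*_{\langle c\rangle}F_-$. This is free of rank three, which is absurd. Hence $W\leq L/2$.

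Let $u_v$ be translation by $\omega$, where $\Im\omega>0$. The line $\Im z=W/2$ contains fixed points of meridians $u'\in F_+$ at spacing $L/2$, each with $|\rho(c,u')|=4$. Their horoballs have diameter $\mu L/4$. These horoballs and their translates by multiples of $\omega$ are disjoint. So the lattice spanned by $L/2$ and $\omega$ has no non-zero vector shorter than $\mu L/4$, and its co-area satisfies
\[ \frac L2\,\Im\omega\geq\frac{\sqrt3}{2}\Bigl(\frac{\mu L}{4}\Bigr)^2 . \]
It follows that
\begin{equation}\label{gap}
p_v\,\Im\omega\geq\frac{7\sqrt6}{16}L>L\geq W+\frac L2 .
\end{equation}

Let $J$ be the stabiliser of $v$ in $H^*$. Then $H^*=HJ$, since $H$ has only one further class of cusps. The set $\{|\Im z|>W/2+L/4\}$ is precisely invariant under $J$ in $H^*$. By (\ref{gap}) its complement in $\IC$ is precisely invariant under $J$ in $\langle J,r_v\rangle$. The ping-pong lemma gives
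\[ G_0:=\langle H^*,r_v\rangle=H^**_J\langle J,r_v\rangle . \]

The subgroup $\langle H,r_v\rangle$ has index two in $G_0$, and the second combination theorem \cite{Mas4} applies to it. Its quotient is obtained by cutting $\IH^3/H$ along the vertical annuli over the lines $\Im z=\pm\frac12p_v\Im\omega$, discarding the outer parts, and gluing the annuli by $r_v$. So it is geometrically finite, the cusp at $v$ now has rank two, and there are no new cusps. Its conformal boundary is a four-times punctured sphere.

Now (A2) follows as in case (II). Killing $r_v$ gives (A1), and (A3) holds because an involution is conjugate into a factor of the amalgam. Finally $G_0$ is generated by $H^*$ and an element fixing a point of $\Lambda(H^*)$. Any two translates of $\Lambda(H^*)$ are therefore joined by a sequence of translates, each meeting the next. Their union is dense in $\Lambda(G_0)$, which gives (A4).
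\end{proof}

\subsection{Adjoining elliptic points}

Let $G$ be admissible of level $k$. Let $\cA\subset\cC$ be a union of $m\in\{0,1,2\}$ orbits of elliptic points, and put $S=\Lambda(G)\cup\cA$. By (A3) each point of $\cA$ is joined to $\Lambda(G)$ by the axis of an involution. Together with (A4) this shows that
\begin{equation}\label{chainS}
S\setminus\{v\}\mbox{ is chained at every }v\in\cC\setminus\Lambda(G).
\end{equation}

\begin{lemma}\label{adjoin}
Suppose that $D_v(S)\leq6.1$ for all $v\in\cA$. Then $G'=\langle G,\,r_v:v\in\cA\rangle$ is admissible of level $k+m$. Each orbit in $\cA$ gives a new puncture and a new orbit of elliptic points, and the other elliptic points of $G$ remain elliptic. The new elliptic points are not wide for $G'$.
\end{lemma}
\begin{proof}
For $v\in\cA$ choose $v$-coordinates in which the involution of $G$ fixing $v$ is $j_v(z)=-z$. By symmetry $S\setminus\{v\}\subset\{|z|\leq3.05\}$. Let $E_v$ be the closed disc $\{|z|\geq4.1\}\cup\{\infty\}$. If $v'$ is another point of $\cA$, then by (\ref{change}) the disc $E_{v'}$ lies in $\{|z|\leq3.05+1/1.05\}$, and so misses $E_v$. Thus $E_v$ is precisely invariant under $\langle j_v\rangle$ in $G$. Since $P_v>8.2$, the disc $\{|z|\leq4.1\}$ is precisely invariant under $\langle j_v\rangle$ in the infinite dihedral group $\langle j_v,r_v\rangle$.

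Apply the first combination theorem \cite[VII.C.2]{Mas} once for each orbit. The group $G'$ is obtained by amalgamating $G$ with $\langle j_v,r_v\rangle$ along $\langle j_v\rangle$. It is geometrically finite, and its parabolic and elliptic elements are conjugate into the factors. In the conformal boundary, the disc $E_v/\langle j_v\rangle$ is replaced by a disc with one puncture and one cone point, the image of $z=P_v/2$. This gives saturation and (A2). Conditions (A1), (A3) and (A4) follow as in Lemma \ref{start}, using (\ref{chainS}) and the translates of $S$ for the last.

Let $x\leq4.1$ be the supremum of $|z|$ on $\Lambda(G')\setminus E_v$, taken over all $v\in\cA$. The combination theorem also shows that every finite point of $\Lambda(G')$ is within $x$ of a multiple of $P_v$. Hence $|z|\geq8.32-x$ on $\Lambda(G')\cap E_v$. Every point of $\Lambda(G')\setminus\Lambda(G)$ lies in some $E_{v'}$, so (\ref{change}) gives
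\[ x\leq3.05+\frac1{5.27-x}. \]
This says that $(x-4.16)^2\geq0.2321$, and so $x<3.68$. The point $P_v/2$ is therefore at distance at least $0.48$ from $\Lambda(G')$. If it belongs to $\cC$, then by (\ref{change}) the diameter of $\Lambda(G')$ in its coordinates is at most $2/0.48<4.75$.
\end{proof}

\section{Removing the wide points}

\subsection{Area method}

Keep the notation $G,\cA,S,k,m$, and let $Y$ be the convex hull of $S$. By Thurston's theorem \cite{Th,EM}, $\partial Y/G$ is a complete hyperbolic $2$-orbifold homeomorphic to $(\Omega(G)\setminus\cA)/G$. Its ends are covered by vertical walls and so are cusps. By (A2) its area is $2\pi(k+1)+\pi m$.

Inequivalent horoballs $B_v$ cut out disjoint parts of this orbifold, and we estimate these by Lemma \ref{areas}. The bounds there are halved when the stabiliser of $v$ contains an involution. The horoballs at $x_a$ and $x_b$ contribute at least $\mu$ each. Let $C_i$ be the contribution at $y_i$. Then (\ref{chainS}) gives
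\begin{equation}\label{budget1}
\sum_{v\in\cA/G}D_v(S)+\sum_{i=1}^kC_i+2\mu\leq2\pi(k+1)+\pi m .
\end{equation}

Call an admissible group \emph{good} if, for each $i$, its limit set has a subset chained at $y_i$ of diameter at least $4.75$. For a good group every $C_i>6.36>2\pi$.

\begin{lemma}\label{good}
The level of a good group is bounded by an absolute constant, and all its wide points are elliptic.
\end{lemma}
\begin{proof}
Take $\cA$ empty. Then (\ref{budget1}) gives $(6.36-2\pi)k\leq2\pi-2\mu$. A wide point with trivial stabiliser would add at least $2A(2.375)>4.06$ to the left side of (\ref{budget1}), by Lemma \ref{areas}(a) and (\ref{numA}). This is impossible, since $2\pi-2\mu<3.91$.
\end{proof}

\subsection{Triangulation method}

For $k=0$ and $m=1$, inequality (\ref{budget1}) gives only $D_v(S)<7.05$. We need the following improvement in order to apply Lemma \ref{adjoin} for the first time.

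\begin{lemma}\label{first}
Let $v\in\cC$ be an elliptic point of $G_0$, and let $S=\Lambda(G_0)\cup G_0v$. Then $D_v(S)<6.08$.
\end{lemma}
\begin{proof}
The orbifold $\partial Y/G_0$ is a sphere with one cone point of order $2$ and cusps at $x_a$, $x_b$ and $v$. At each cusp normalise the intrinsic height to agree with $t$ high up, and take the horodisc of height greater than $1$. It maps into the corresponding horoball. The horocycles at $x_a$ and $x_b$ have length $\mu$. The length $\ell$ of the horocycle at $v$ is half the perimeter of the Euclidean convex hull of $S\setminus\{v\}$, so $D_v(S)\leq\ell$.

We claim that in the universal cover a horodisc belonging to $v$ meets no other horodisc. Two which meet must map into the same horoball. As in the proof of Theorem \ref{relations}, the greatest overlap then gives a simple geodesic of $\partial Y$ which runs from $v$ to $v$ inside $B_v$. If $S$ lies in a circle this is impossible, because by (\ref{chainS}) the set $Y\cap B_v$ is a vertical half-strip. Otherwise the geodesic and $v$ form a Jordan curve on the sphere $\partial Y\cup S$. The geodesic bounds no monogon, so there are points of $S$ on both sides. By (\ref{chainS}), two points of $S$ on opposite sides are joined by a geodesic of $\IH^3$ missing $B_v$. In the convex body $Y\cup S$ the Jordan curve links this chord. But the curve contracts vertically to $v$ without meeting the chord. This proves the claim.

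We use Penner's coordinates \cite{Pen}. An arc between cusps has $\lambda$-length $e^{d/2}$, where $d$ is its length between the horodiscs. The horocyclic arc at a corner of an ideal triangle has length $\lambda_3/(\lambda_1\lambda_2)$, where $\lambda_3$ belongs to the opposite side.

Choose three disjoint geodesic arcs from $v$ to $v$. The first two bound monogons about $x_a$ and $x_b$, and the third runs to the cone point and back. What remains is an ideal triangle. If their $\lambda$-lengths are $x,y,z$, then
\begin{equation}\label{ell}
\ell=\frac2x+\frac2y+\frac{x^2+y^2+z^2}{xyz}.
\end{equation}
By the claim $z\geq1$. Also $x=\mu\lambda^2\geq\mu$, where $\lambda\geq1$ belongs to the arc from $v$ to $x_a$ inside the monogon. Similarly $y\geq\mu$.

Each of the three arcs can be exchanged for another while the other two are kept fixed. By Ptolemy's relation the new $\lambda$-lengths satisfy
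\[ xx'=(y+z)^2,\qquad yy'=(x+z)^2,\qquad zz'=x^2+y^2 . \]
Choose the arcs with $x+y+z$ least. Then
\[ x\leq y+z,\qquad y\leq x+z,\qquad z^2\leq x^2+y^2 . \]
In this region all three partial derivatives of (\ref{ell}) are non-positive. Replace each coordinate by its minimum with $s$, let $s$ decrease to $\mu$, and then decrease $z$ to $1$. This path stays in the region and ends at $(\mu,\mu,1)$. Hence
\[ \ell\leq\frac4\mu+2+\frac1{\mu^2}=6.070\ldots. \]
\end{proof}

\subsection{Combining the methods}

\begin{theorem}\label{nowide}
If $H$ is flexible, there is an admissible group with no wide points.
\end{theorem}
\begin{proof}
All the groups constructed below are good, so by Lemma \ref{good} only elliptic points need attention.

If $G_0$ has no wide point we are done. Otherwise let $v_1$ be a wide point, and let $v_2$ represent the other orbit of elliptic points. By Lemmas \ref{first} and \ref{adjoin}, $G_1=\langle G_0,r_{v_1}\rangle$ is admissible. It is good because $\Lambda(G_0)$ is chained at $v_1$ and $v_1$ is wide for $G_0$. Its new elliptic points are not wide, so we are done unless $v_2$ is wide for $G_1$. Suppose that it is, and put
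\[ S=\Lambda(G_0)\cup G_0v_1\cup G_0v_2 . \]

Suppose first that $D_{v_1}(S)\leq6$. Since $D_{v_1}(S)>4.75$, inequality (\ref{budget1}) with $k=0$ and $m=2$ gives
\[ D_{v_2}(S)<4\pi-2\mu-4.75<5.44 . \]
So Lemma \ref{adjoin} applies to $G_0$ and both orbits at once. The resulting group contains $G_1$, and it is good because $v_2$ is wide for $G_1$. All its elliptic points are new, so none is wide.

Now suppose that $D_{v_1}(S)>6$. We adjoin wide points one orbit at a time, beginning with $v_2$. Let $G_k$, $k\geq1$, be the good group reached so far, let $v$ be the next wide point, and put $S'=\Lambda(G_k)\cup G_kv$. Then $S'\supset S$. By (\ref{chainS}) and Lemma \ref{areas}(c), the contribution at $y_1=v_1$ to (\ref{budget1}) exceeds $7.25$. The other $k-1$ contributions exceed $2\pi$. Therefore
\[ D_v(S')<5\pi-2\mu-7.25<6.1 . \]
By Lemma \ref{adjoin}, $G_{k+1}=\langle G_k,r_v\rangle$ is admissible, and it is good because $v$ was wide. The level is bounded by Lemma \ref{good}, so the process ends at a group with no wide points.
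\end{proof}

\section{Finite Co-volume}\label{fincov}

\begin{theorem}\label{lift}
If $|\rho|\geq\sqrt2$ for all pairs of meridians with different fixed points, then $H$ is a lattice.
\end{theorem}
\begin{proof}
Suppose not, so that Lemma \ref{cases} applies.

If $H$ is flexible, take the group $G$ of Theorem \ref{nowide}. By Theorem \ref{relations}, $H\cap N\subset N_G$. By (A1), and because $h$ inverts $a$ and $b$, the group $H\cap N$ is then the normal closure of $a^p$ and $b^q$ in $H$. Thus $\G\cong\IZ_p*\IZ_q$, which is not a lattice.

Suppose that $H$ is not flexible. In case (I), and in case (III) when the fixed point $v$ of $c$ is not in $\cC$, put $G=H$. In the remaining case $c=u_v^{\pm k}$ for some $k\geq1$. There is a meridian $u'\in F_+$ with $|\rho(c,u')|=4$, so $|\rho(u_v,u')|=4/k$ and $k\leq2$. The square root of $c$ normalises each of the thrice-punctured sphere groups $F_\pm$, and hence normalises $H$. So $G=\langle H,u_v\rangle$ contains $H$ with index at most two.

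In each of these cases $G$ is geometrically finite and contains $u_v$ for all $v\in\cC\cap\Lambda(G)$. Its conformal boundary is a non-empty union of turnovers, covered by round discs. By Lemma \ref{turn} and Theorem \ref{relations}, $G/N_G$ is isomorphic to a subgroup of $\G^*$ containing $\G$. It is therefore a lattice.

On the other hand $G/N_G$ is the fundamental group of a compact orbifold $Z$. To obtain $Z$, take the compact core of $\IH^3/G$, and along each cusp coming from $\cC$ attach a $2$-handle with core of order $p_v$, or its quotient by a half-turn. Each component of $\partial Z$ is a turnover whose punctures have become cone points of order at least $7$, or a sphere with four such cone points. So each component has negative Euler characteristic.

The local groups of $Z$ inject into $\G^*$, so $Z$ is finitely covered by a compact orientable manifold $Z'$ whose fundamental group is a torsion-free lattice. As $Z'$ has no boundary spheres it is aspherical, and so $\chi(Z')=0$. But $\chi(Z')=\frac12\chi(\partial Z')<0$, a contradiction.
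\end{proof}

\section{The end product}

We now drop the assumption on $\rho$ and prove the results of the introduction.

\medskip

\noindent{\bf Proof of Theorem \ref{main}.} By Lemma \ref{waist} and Theorem \ref{lift}, some two meridians $u,u'$ generate a lattice $H_0$. By the classification recalled in \S 2.4, $\IH^3/H_0$ is the complement of a hyperbolic two-bridge knot or link $K$, and $u,u'$ are its upper or lower meridian pair.

The group $H_0$ has finite index in $\Pi$. So every $v\in\cC$ is a parabolic fixed point of $H_0$, and is $H_0$-equivalent to the fixed point of $u$ or of $u'$. Since the meridian at $v$ is unique up to inversion, $u_v\in H_0$. Thus $H_0$ is the group generated by all the meridians. It contains $N$, and its image in $\G^*$ is the normal closure of $f$ and $g$, which is $\G$. Hence $H_0$ is the full preimage of $\G$, and
\[ (\IH^3\setminus\Sigma)/\G\;\cong\;\IH^3/H_0\;\cong\;\IS^3\setminus K . \]
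This identification takes the meridians of $\Sigma/\G$ to those of $K$. Restoring the axes gives $\IH^3/\G\cong\cO(K;p,q)$.

Conversely, let $K$ be a hyperbolic two-bridge knot or link and let $p,q\geq7$. By the Shimizu--Leutbecher lemma its complement has disjoint cusp neighbourhoods whose meridians have length $1$. The filling curves then have length greater than $2\pi$. So $\cO(K;p,q)$ is negatively curved by the $2\pi$-theorem \cite{BH}, and is hyperbolic by the orbifold theorem \cite{BLP}. Its group is generated by two meridians, of orders $p$ and $q$. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{pairs}.} If the first alternative of Lemma \ref{waist} holds, the argument above shows that $K$ is the figure eight knot or $5_2$. Otherwise Theorem \ref{lift} lets us take $\{u,u'\}=\{a,b\}$, and these meridians map to the primitive rotations $f$ and $g$. \hfill$\Box$

\medskip

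\noindent{\bf Proof of Corollaries \ref{thin} and \ref{two}.} The orbifold $\cO(K;p,q)$ is compact and its singular set has no vertices. This gives Corollary \ref{thin}. If a lattice is generated by an involution $j$ and an element $f$ of finite order at least $7$, then $\langle f,jfj\rangle$ has index at most two in it. Theorem \ref{main} applies to this subgroup. Its two orders agree because $j$ normalises the subgroup and exchanges the two axes. \hfill$\Box$

\end{document}
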